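\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Re{\operatorname{Re}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Global exact controllability for the $1$-d Navier-Stokes-Fourier equations, uniformly in the viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a viscous, heat-conducting ideal gas in an interval can be driven exactly, by boundary controls, from any $H^1$ state with positive density and temperature to any constant state with non-zero velocity. The control time depends neither on the initial state nor on the viscosity, and the controls remain bounded in $L^\infty$ as the viscosity and the heat conductivity tend to zero. The proof combines a propagation estimate for large solutions, based on the effective viscous flux, with a local controllability result whose cost is exponential in the Reynolds number.
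\end{abstract}

\section{Introduction}

We study the Navier-Stokes-Fourier system for an ideal polytropic gas in an interval $(0,L)$:
\begin{equation}\label{NSF}
\left\{\begin{array}{ll}
\rho_t+(\rho u)_x=0&\text{ in }(0,T)\times(0,L),\\
\rho(u_t+uu_x)+(\rho\theta)_x=\varepsilon u_{xx}&\text{ in }(0,T)\times(0,L),\\
c_v\rho(\theta_t+u\theta_x)+\rho\theta u_x=\varepsilon\kappa\theta_{xx}+\varepsilon u_x^2&\text{ in }(0,T)\times(0,L).
\end{array}\right.
\end{equation}
The unknown $U=(\rho,u,\theta)$ consists of the density, the velocity and the temperature, and takes its values in $\mathcal O=(0,\infty)\times\R\times(0,\infty)$. The gas constant is normalized to $1$, the constants $c_v,\kappa>0$ are arbitrary, and $\varepsilon\in(0,1]$ is the viscosity. By a \emph{solution} we always mean an $\mathcal O$-valued strong solution:
$$
U\in C^0([0,T];H^1(0,L))\cap H^1(0,T;L^2(0,L)),\qquad (u,\theta)\in L^2(0,T;H^2(0,L)).
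$$
The controls are the values of $u$ and $\theta$ at both ends of the interval, and the values of $\rho$ on the inflow boundary
$$
\Sigma_{\rm in}=\{(t,0):u(t,0)>0\}\cup\{(t,L):u(t,L)<0\}.
$$
As is customary, we construct a solution and read the controls off its traces. We prove the following theorem.

\begin{theorem}\label{Thm-Main}
Let $\overline U=(\overline\rho,\overline u,\overline\theta)\in\mathcal O$ with $\overline u\neq0$. There exists $T_*>0$, depending only on $L$, $c_v$, $\kappa$ and $\overline U$, and for every $A>0$ there exists $C_A>0$, with the following property.

For all $T\geq T_*$, all $\varepsilon\in(0,1]$ and all $U_0=(\rho_0,u_0,\theta_0)\in H^1(0,L;\mathcal O)$ satisfying
\begin{equation}\label{Data}
|\log\rho_0|+|u_0|+|\log\theta_0|\leq A\quad\text{ in }(0,L),
\end{equation}
there exists a solution $U$ of \eqref{NSF} such that
$$
U(0,\cdot)=U_0,\qquad U(T,\cdot)=\overline U\quad\text{ in }(0,L),
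$$
and whose controls satisfy
\begin{equation}\label{Cost}
|u|+|\log\theta|\leq C_A\ \text{ on }[0,T]\times\{0,L\},\qquad|\log\rho|\leq C_A\ \text{ on }\Sigma_{\rm in}.
\end{equation}
Moreover, $\int_0^L\rho(1+u^2+\theta)\,dx\leq C_A$ for all $t\in[0,T]$.
\end{theorem}

The problem of controlling a viscous equation at a cost which stays bounded in the inviscid limit was raised by Coron and Guerrero \cite{CG} for the linear transport-diffusion equation; see \cite{LL,KL} for recent progress on that equation. In the nonlinear setting, Glass and Guerrero \cite{GG} proved uniform global controllability to non-zero constants for the Burgers equation, and L\'eautaud \cite{Leautaud} treated general scalar conservation laws. Both proofs rely on the comparison principle. Theorem \ref{Thm-Main} answers the same question for the full system of gas dynamics with its physical viscosity, which has no comparison principle and is only partially parabolic.

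To our knowledge, Theorem \ref{Thm-Main} is new even for fixed $\varepsilon$, as the available exact controllability results for viscous compressible fluids are local. For barotropic fluids we refer to \cite{Amosova,EGGP,ES} in one dimension and to \cite{EGG} in dimensions two and three. The heat-conducting case is due to Molina \cite{Molina}, and was extended to magnetohydrodynamics in \cite{Tao}. Linear parabolic-transport systems are studied in \cite{BKL}. The assumption $\overline u\neq0$ is the usual one in this theory: at rest, the linearized system is not null-controllable \cite{Maity}. For $\varepsilon=0$, the controllability of entropy solutions is studied in \cite{Glass07,Glass14,Euler26}.

The overall plan of our proof is that of \cite{GG,Leautaud}. We first bring the solution exponentially close to a fast constant state, we travel between constant states along viscous waves, and we remove the exponentially small errors by local controls. Each step requires a different argument for \eqref{NSF}. In the first one, the comparison principle is replaced by a relative entropy estimate \cite{Dafermos}, localized behind a front whose motion depends on the solution, an idea related to the shifts of Leger and Vasseur \cite{LV}. The density behind the front is estimated through the effective viscous flux, as in the work of Kazhikhov and Shelukhin \cite{KS}. In the second step we use shocks of large amplitude, without any assumption on their stability. In the third one, following Ervedoza, Glass and Guerrero \cite{EGG}, we straighten the particle paths into a uniform translation and treat the transport and parabolic parts separately. We then combine the source term method of \cite{LTT} with a construction in the spirit of Jones \cite{Jones} and Littman \cite{Littman}, which gives a cost $e^{C/\varepsilon}$.

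\medskip\noindent
{\it Outline.} Section \ref{Sec-Strategy} states the three main steps. They are proved in Sections \ref{Sec-Local}, \ref{Sec-Flush} and \ref{Sec-Shock}, and combined in Section \ref{Sec-Proof}. Section \ref{Sec-Further} discusses what remains open. Appendix \ref{App} contains a short time existence result.

\section{General strategy}\label{Sec-Strategy}

\subsection{Scaling}

Given a reference state $(\rho_*,u_*,\theta_*)\in\mathcal O$, we set
\begin{equation}\label{Scaling}
\rho=\rho_*\rho',\quad u=\sqrt{\theta_*}\,u',\quad\theta=\theta_*\theta',\qquad x'=\frac{\rho_*\sqrt{\theta_*}}{\varepsilon}\,x,\quad t'=\frac{\rho_*\theta_*}{\varepsilon}\,t.
\end{equation}
This gives \eqref{NSF} with $\varepsilon=1$ on an interval $(0,\ell)$, and the reference state becomes $U_M$, where
$$
\ell=\frac{\rho_*\sqrt{\theta_*}\,L}{\varepsilon},\qquad U_M=(1,M,1),\qquad M=\frac{u_*}{\sqrt{\theta_*}}.
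$$
A time $C\ell$ in the new variables is a time $CL/\sqrt{\theta_*}$ in the original ones. We therefore need control times which are linear in the Reynolds number $\ell$.

Except in Sections \ref{Sec-Proof} and \ref{Sec-Further}, we take $\varepsilon=1$ and work on $(0,\ell)$ with $\ell\geq\ell_0$, where $\ell_0\in(0,1]$ is fixed.

\subsection{Main steps of the proof}

The first ingredient is a local result with an explicit radius.

\begin{theorem}\label{Thm-Local}
Let $M\neq0$. There exist $C,K_0>0$ such that, for all $\ell\geq\ell_0$ and all $U_0$ with $\norm{U_0-U_M}_{H^1(0,\ell)}\leq e^{-K_0\ell}$, there is a solution on $[0,C\ell]$ with $U(0)=U_0$, $U(C\ell)=U_M$ and $|U-U_M|\leq1/2$.
\end{theorem}

To enter this neighborhood we use the constant controls
\begin{equation}\label{BC}
U(t,0)=(1,M,1),\qquad(u,\theta)(t,\ell)=(M,1).
\end{equation}
We measure the size of a state by its relative entropy. With $H(z)=z-1-\log z$, it is given by
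$$
E(U)=\int_0^\ell\eta\,dx,\qquad\eta=\rho\Big(\frac{(u-M)^2}{2}+c_vH(\theta)+H(1/\rho)\Big).
$$

\begin{theorem}\label{Thm-Flush}
There exists $M_0\geq2$, depending only on $c_v$ and $\kappa$, such that for all $M\geq M_0$ and $K>0$ there is $C>0$ with the following property. For all $\ell\geq\ell_0$ and all $U_0\in H^1(0,\ell;\mathcal O)$ satisfying \eqref{BC}, there is a global solution of \eqref{NSF}, \eqref{BC} starting from $U_0$, along which $E$ is non-increasing, and
$$
\norm{U(t)-U_M}_{H^1(0,\ell)}\leq e^{-K\ell}\quad\text{ for some }t\leq C(E(U_0)+\ell).
$$
\end{theorem}

The compatibility of $U_0$ with \eqref{BC} is not a restriction, because of the next lemma, proved in Appendix \ref{App}.

\begin{lemma}\label{Lem-Short}
Let $\ell,M>0$ and $U_0\in H^1(0,\ell;\mathcal O)$.
\begin{enumerate}
\item If $U_0$ satisfies \eqref{BC}, then \eqref{NSF}, \eqref{BC} has a solution starting from $U_0$, on a time interval whose length depends only on $\ell$, $M$, an upper bound for $\norm{U_0}_{H^1}$ and lower bounds for $\rho_0,\theta_0$.
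\item In general, there exist $\tau\in(0,\ell]$ and a solution on $[0,\tau]$ starting from $U_0$ such that $U(\tau)$ satisfies \eqref{BC} and $E(U(t))\leq E(U_0)+\ell$ on $[0,\tau]$. The boundary values of $u$ and $\theta$ stay between their initial and final values, and $\norm{\log\rho}_{L^\infty}\leq\norm{\log\rho_0}_{L^\infty}+2$.
\end{enumerate}
\end{lemma}

These results allow us to reach states of large Mach number. The other ones are reached by shocks. We write $U_a\to U_b$ if there is a compressive shock of the Euler equations, with $U_a$ ahead (the low pressure side) and $U_b$ behind, whose speed $\varsigma$ is non-zero and such that $U_a$ lies on the side $\varsigma x\to+\infty$. An observer at a fixed position thus sees first $U_a$ and then $U_b$.

\begin{theorem}\label{Thm-Shock}
Assume $U_a\to U_b$ and let $K>0$. There exist $C>0$ and a compact subset of $\mathcal O$ such that, for all $\ell\geq\ell_0$, there is a solution on $[0,C\ell]$ with values in this set satisfying $U(0)=U_a$ and $\norm{U(C\ell)-U_b}_{H^1(0,\ell)}\leq e^{-K\ell}$.
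\end{theorem}

\noindent{\bf Notations.} Unless otherwise stated, the positive constants $c$ and $C$ may depend on $c_v$, $\kappa$, $\ell_0$ and the constant states under consideration, but not on $\ell$ or on the initial data. We write $\norm\cdot$ and $\norm\cdot_\infty$ for the $L^2$ and $L^\infty$ norms in space, $L^p(L^q)$ for the time-space Lebesgue spaces, and $z_\pm=\max(\pm z,0)$.

\section{Local controllability on long intervals}\label{Sec-Local}

In this section we prove Theorem \ref{Thm-Local}. By reflection we may assume $M=-m$ with $m>0$.

\subsection{Straightening the particle paths}

Let $\xi$ be the Lagrangian mass coordinate minus $mt$, so that the material derivative becomes $D=\partial_t-m\partial_\xi$. Set
$$
W=(r,w,\vartheta)=(1/\rho-1,\ u+m,\ \theta-1),\qquad\sigma=\frac{w_\xi-\vartheta+r}{1+r}.
$$
Here $\sigma=u_x-(\rho\theta-1)$ is the effective viscous flux. System \eqref{NSF} becomes $\mathcal LW=\mathcal N(W)$, where
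\begin{equation}\label{Lag}
\mathcal LW=\begin{pmatrix}Dr-w_\xi\\ Dw-w_{\xi\xi}+\vartheta_\xi-r_\xi\\ c_vD\vartheta-\kappa\vartheta_{\xi\xi}+w_\xi\end{pmatrix},\qquad
\mathcal N(W)=\begin{pmatrix}0\\-(r\sigma)_\xi\\ \sigma w_\xi-\kappa\big(r\vartheta_\xi/(1+r)\big)_\xi\end{pmatrix}.
\end{equation}
For a time interval $I$, we introduce $\mathcal H=H^1(\R)\times L^2(\R)\times L^2(\R)$, $\mathcal Y(I)=L^2(I;\mathcal H)$ and
$$
\mathcal X(I)=\{W:\ r,Dr\in L^2(I;H^1(\R)),\ \ w,\vartheta\in H^1(I;L^2(\R))\cap L^2(I;H^2(\R))\}.
$$
If $I$ is a half-line, $\mathcal X(I)$ embeds into the bounded continuous functions with values in $H^1(\R)$, and $w_\xi,\vartheta_\xi\in L^2(L^\infty)$. Hence, for $W$ and $W'$ in a small ball,
\begin{equation}\label{Quad}
\norm{\mathcal N(W)-\mathcal N(W')}_{\mathcal Y(I)}\leq C\big(\norm W_{\mathcal X(I)}+\norm{W'}_{\mathcal X(I)}\big)\norm{W-W'}_{\mathcal X(I)},
\end{equation}
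with constants independent of the half-line. We put $\lambda=\ell+4$, and we only require the equations to hold for $\xi\in(1,\lambda-1)$.

\subsection{A right inverse with compact support in time}

\begin{lemma}\label{Lem-Inverse}
There exist $C,C_1>0$ such that, for all $\lambda\geq4$ and $h\in(0,\lambda]$, there is a linear map which to each $F\in\mathcal Y(\R)$ supported in $\{-\lambda\leq t\leq0\}$ associates $W\in\mathcal X(\R)$ supported in $\{-C_1\lambda\leq t\leq h\}$, with
$$
\mathcal LW=F\ \text{ in }\R\times(1,\lambda-1),\qquad\norm W_{\mathcal X(\R)}\leq e^{C\lambda^2/h}\norm F_{\mathcal Y(\R)}.
$$
\end{lemma}

\begin{proof}
All the operations below are linear in $F$, and we assume $\norm F_{\mathcal Y(\R)}=1$. The Laplace transform $\widehat F(s)=\int e^{-st}F\,dt$ is entire, with $\|\widehat F(s)\|_{\mathcal H}\leq\sqrt\lambda\,e^{\lambda(\Re s)_+}$.

\smallskip\noindent{\it The symbol.} Replace $(\partial_t,\partial_\xi)$ by $(s,k)$, and set $q=s-mk$, $a_1=q-k^2$, $a_2=c_vq-\kappa k^2$. The symbol of $\mathcal L$ and its adjugate are
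$$
\mathcal L(s,k)=\begin{pmatrix}q&-k&0\\-k&a_1&k\\0&k&a_2\end{pmatrix},\qquad
\mathcal L^\natural(s,k)=\begin{pmatrix}a_1a_2-k^2&ka_2&-k^2\\ka_2&qa_2&-qk\\-k^2&-qk&qa_1-k^2\end{pmatrix}.
$$
The determinant $P(s,k)=qa_1a_2-(1+c_v)qk^2+\kappa k^4$ has degree five in $k$, with leading coefficient $-\kappa m$. As $|s|\to\infty$, we have, locally uniformly in $z\in\C$,
$$
m^4s^{-4}P\Big(s,\frac{s-z}m\Big)\to\kappa(z+1),\qquad s^{-3}P(s,z\sqrt s)\to(1-z^2)(c_v-\kappa z^2).
$$
By Rouch\'e's theorem, there is $s_0\geq1$ such that for $|s|\geq s_0$ one root $k_0(s)=s/m+O(1)$ is simple and holomorphic, and the four other roots are $O(|s|^{1/2})$. Increasing $s_0$, we may assume that these four roots satisfy $|\Re k|\geq c|s|^{1/2}$ in
$$
\mathcal S=\{s:\ |s|\geq s_0,\ |\arg s|\leq3\pi/4\}.
$$
Thus $\Pi(s,k)=P(s,k)/(k-k_0(s))$ is holomorphic in $s$ and
\begin{equation}\label{Pi}
|\Pi(s,i\omega)|\geq c(|s|+\omega^2)^2,\qquad s\in\mathcal S,\ \omega\in\R.
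\end{equation}
Next, let $s\in\C$ be arbitrary, and let $Z$ solve $P(s,\partial_\xi)Z=f$ in $(0,\lambda)$ with Cauchy data $\gamma=(\partial_\xi^jZ(0))_{0\leq j\leq4}$. Factorizing $P$ into five first order operators, we get
\begin{equation}\label{ODE}
\norm Z_{H^5(0,\lambda)}\leq e^{C\lambda(1+|s|^{1/2}+(\Re s)_+)}\big(|\gamma|+\norm f_{L^2(0,\lambda)}\big).
\end{equation}
When $f=0$, the same bound holds in $H^6(0,\lambda)$.

\smallskip\noindent{\it A solution for $s\in\mathcal S$.} Let $\zeta\in C_c^\infty(-1,\lambda+1)$ be equal to $1$ on $[0,\lambda]$, with derivatives bounded independently of $\lambda$. We invert first the transport factor and then, on the whole line, the parabolic one:
$$
G(s,\xi)=\zeta(\xi)\int_{-1}^\xi e^{k_0(s)(\xi-\xi')}\widehat F(s,\xi')\,d\xi',\qquad Z^\flat=\Pi(s,\partial_\xi)^{-1}G,\qquad W^\flat=\mathcal L^\natural(s,\partial_\xi)Z^\flat.
$$
Then $P(s,\partial_\xi)Z^\flat=(\partial_\xi-k_0)G=\widehat F$ in $(0,\lambda)$. Since $\xi\geq\xi'$ in the integral,
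\begin{equation}\label{G}
\norm G_{\mathcal H}+\norm{(\partial_\xi-k_0)G}_{\mathcal H}\leq e^{C\lambda(1+(\Re s)_+)}.
\end{equation}
By \eqref{Pi}, $\|Z^\flat\|_{H^5}\leq C\norm G_{H^1}$. Hence the Cauchy data $\gamma(s)$ of $Z^\flat$ at $\xi=0$, which are holomorphic in $\mathcal S$, satisfy
\begin{equation}\label{gamma}
|\gamma(s)|\leq|s|\,e^{C\lambda(1+(\Re s)_+)}.
\end{equation}
Let $p_0=2s_0$. On the line $\Re s=p_0+1$ we use the norm
$$
[W]_s=\norm r_{H^1}+\norm{(s-m\partial_\xi)r}_{H^1}+|s|\norm{(w,\vartheta)}_{L^2}+\norm{(w,\vartheta)}_{H^2}.
$$
By Plancherel's theorem, the $L^2$ norm of $[\widehat W(s)]_s$ on this line is equivalent to $\|e^{-(p_0+1)t}W\|_{\mathcal X(\R)}$. For $k=i\omega$ we have $|a_1|+|a_2|+|q|\leq C(|s|+\omega^2)$ and $|q|\leq C(1+|i\omega-k_0|)$. Using \eqref{Pi} on each entry of $\mathcal L^\natural/\Pi$, we obtain on this line
\begin{equation}\label{Wflat}
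[W^\flat]_s\leq C\big(\norm G_{\mathcal H}+\norm{(\partial_\xi-k_0)G}_{\mathcal H}\big)\leq e^{C\lambda}\|\widehat F(s)\|_{\mathcal H}.
\end{equation}

\smallskip\noindent{\it Correction of the Cauchy data.} Let $K\geq1$ be fixed below, and define
$$
N=\frac{4eK^2\lambda^2}h,\qquad\alpha_j=\frac{hN}{4(N+j)^2},\qquad\mu(s)=e^{-3hs/4}\prod_{j\geq1}\frac{\sinh(\alpha_js)}{\alpha_js}.
$$
We have $\sum\alpha_j\leq h/4$ and $|z^{-1}\sinh z|\leq e^{|\Re z|}\min(1,|z|^{-1})$, and at least $K\lambda|s|^{1/2}-N-1$ indices satisfy $\alpha_j|s|\geq e$. Therefore $\mu$ is entire, $\mu(0)=1$ and
\begin{equation}\label{mu}
|\mu(s)|\leq\exp\Big(N+1-K\lambda|s|^{1/2}-\frac h2(\Re s)_++h(\Re s)_-\Big).
\end{equation}
For $p\in\{p_0,p_0+2\}$, let $\Gamma_p=\{p+\varrho e^{\pm3i\pi/4}:\varrho\geq0\}$, oriented upwards. This contour and the region to its right lie in $\mathcal S$. For $s\notin\Gamma_p$ we set
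$$
\beta_p(s)=\frac1{2i\pi}\int_{\Gamma_p}\frac{\mu(s-z)}{s-z}\gamma(z)\,dz,\qquad
\tilde\gamma(s)=\begin{cases}\gamma(s)-\beta_p(s)&\text{to the right of }\Gamma_p,\\-\beta_p(s)&\text{to the left of }\Gamma_p.\end{cases}
$$
By the residue theorem, $\beta_{p_0+2}-\beta_{p_0}$ equals $-\gamma$ between the two contours and $0$ elsewhere. The two definitions of $\tilde\gamma$ thus agree, and $\tilde\gamma$ is entire. Each $s$ is at distance at least $1/2$ from one of the contours, so \eqref{gamma} and \eqref{mu} give
\begin{equation}\label{tgamma}
|\tilde\gamma(s)|\leq C_{\lambda,h,K}(1+|s|)\,e^{C\lambda(\Re s)_++h(\Re s)_-}.
\end{equation}
If $\Re s=p_0+1$ and $z\in\Gamma_{p_0}$, then $\Re(s-z)\geq1$ and $|s-z|\geq c(|s|+|z|)$. Hence, on this line,
$$
|\beta_{p_0}(s)|\leq\exp\big(N+C\lambda-cK\lambda|s|^{1/2}\big),
$$
with $c,C$ independent of $K$. Let $Z^\sharp$ solve $P(s,\partial_\xi)Z^\sharp=0$ in $(0,\lambda)$ with Cauchy data $\beta_{p_0}(s)$, and let $W^\sharp=\mathcal L^\natural(s,\partial_\xi)Z^\sharp$. By \eqref{ODE}, we can fix $K$, independently of $\lambda$ and $h$, so that
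\begin{equation}\label{Wsharp}
\|W^\sharp(s)\|_{H^2(0,\lambda)}\leq|s|^{-2}e^{C\lambda^2/h}\quad\text{ for }\Re s=p_0+1.
\end{equation}

\smallskip\noindent{\it Conclusion.} For $s\in\C$, let $\tilde Z(s)$ solve $P(s,\partial_\xi)\tilde Z=\widehat F(s)$ in $(0,\lambda)$ with Cauchy data $\tilde\gamma(s)$. Let $\zeta_1\in C_c^\infty(0,\lambda)$ be equal to $1$ on $[1,\lambda-1]$, with derivatives bounded independently of $\lambda$, and set $\widehat W=\zeta_1\mathcal L^\natural(s,\partial_\xi)\tilde Z$. This function is entire, and $\mathcal L(s,\partial_\xi)\widehat W=\widehat F$ in $(1,\lambda-1)$. By \eqref{ODE} and \eqref{tgamma},
$$
\|\widehat W(s)\|_{L^2}\leq C_{\lambda,h}\exp\big(C\lambda|s|^{1/2}+C_1\lambda(\Re s)_++h(\Re s)_-\big).
$$
On $\Re s=p_0+1$ we have $\widehat W=\zeta_1(W^\flat-W^\sharp)$, which is bounded and square integrable. The Phragm\'en-Lindel\"of principle, applied on each side of this line, removes the term $C\lambda|s|^{1/2}$. By the Paley-Wiener theorem, $\widehat W$ is the Laplace transform of a function $W$ supported in $\{-C_1\lambda\leq t\leq h\}$. The bound on $W$ follows from \eqref{Wflat}, \eqref{Wsharp} and Plancherel's theorem, the weight $e^{-(p_0+1)t}$ costing a factor $e^{C\lambda}\leq e^{C\lambda^2/h}$.
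\end{proof}

\subsection{Proof of Theorem \ref{Thm-Local}}

{\it The linear control problem.} We set
$$
T=(C_1+2)\lambda,\qquad T_j=T-(2/3)^j\lambda,\qquad n_j=(3/2)^j\lambda\qquad(j\geq0),
$$
together with $I_0=(0,\infty)$ and $I_j=(T_j,\infty)$ for $j\geq1$. For $B>0$ to be chosen, let
$$
\norm F_*=\sup_{j\geq0}e^{Bn_j}\norm F_{\mathcal Y(I_j)},\qquad\norm W_{**}=\sup_{j\geq0}e^{Bn_j/2}\norm W_{\mathcal X(I_j)}.
$$
Functions for which these norms are finite vanish for $t\geq T$.

Let $W^0\in H^1(\R)$ and $\norm F_*<\infty$. Let $W^f$ solve $\mathcal LW^f=F\mathbf 1_{t<T_0}$ on $(0,T)\times\R$ with $W^f(0)=W^0$. The first order part of $\mathcal L$ is symmetric, so the $H^1$ energy estimate gives
$$
\|W^f\|_{\mathcal X(0,T)}\leq e^{C\lambda}\big(\|W^0\|_{H^1}+\norm F_{\mathcal Y(I_0)}\big).
$$
Let $\chi(t)$ be equal to $1$ for $t\leq T_0$, to $0$ for $t\geq T_1$, and affine in between. Define
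$$
F_0=F\mathbf 1_{(T_0,T_1)}-\chi'\operatorname{diag}(1,1,c_v)W^f,\qquad F_j=F\mathbf 1_{(T_j,T_{j+1})}\quad(j\geq1).
$$
After a translation in time, we apply Lemma \ref{Lem-Inverse} to $F_j$ with $h=T_{j+2}-T_{j+1}$. We get $W_j$ supported in $\{\lambda\leq t\leq T_{j+2}\}$ with $\norm{W_j}_{\mathcal X}\leq e^{Cn_j}\norm{F_j}_{\mathcal Y}$. The function $W=\chi W^f+\sum_jW_j$ satisfies $W(0)=W^0$ and $\mathcal LW=F$ for $\xi\in(1,\lambda-1)$. For $j\geq1$, only the $W_i$ with $i\geq j-1$ contribute on $I_j$. Hence, for all $j\geq0$ and some $C_2\geq1$ independent of $B$,
$$
\norm W_{\mathcal X(I_j)}\leq\sum_{i\geq(j-1)_+}e^{(C_2-B)n_i}\big(\norm F_*+e^{B\lambda}\|W^0\|_{H^1}\big).
$$
We choose $B=4C_2$, so that $\frac23(B-C_2)=B/2$. The linear map $\mathcal T:(W^0,F)\mapsto W$ then satisfies
\begin{equation}\label{Lin}
\|\mathcal T(W^0,F)\|_{**}\leq C\big(\norm F_*+e^{B\lambda}\|W^0\|_{H^1}\big).
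\end{equation}

\smallskip\noindent{\it The fixed point.} Applying \eqref{Quad} on each $I_j$ gives
$$
\norm{\mathcal N(W)-\mathcal N(W')}_*\leq C(\norm W_{**}+\norm{W'}_{**})\norm{W-W'}_{**}.
$$
If $e^{B\lambda}\|W^0\|_{H^1}\leq c$, then by \eqref{Lin} the map $W\mapsto\mathcal T(W^0,\mathcal N(W))$ is a contraction of a ball of radius $Ce^{B\lambda}\|W^0\|_{H^1}$. Its fixed point solves $\mathcal LW=\mathcal N(W)$ for $\xi\in(1,\ell+3)$, with $W(0)=W^0$ and $W(T)=0$.

\smallskip\noindent{\it Back to Eulerian coordinates.} We extend $U_0-U_M$ to $H^1(\R)$, set $\xi=2+\int_0^x\rho_0$, and let $W^0$ be the corresponding data, so that $\|W^0\|_{H^1}\leq Ce^{-K_0\ell}$. For $K_0$ large the fixed point $W$ exists, and we define
$$
X(t,\xi)=\int_2^\xi(1+r(0,\xi'))\,d\xi'+\int_0^t(w+mr)(t',\xi)\,dt'.
$$
The equation $Dr=w_\xi$ gives $X_\xi=1+r$ and $DX=w-m$ for $\xi\in(1,\ell+3)$. Moreover $|X-(\xi-2)|\leq C\lambda\norm W_{L^\infty}<1$ for $K_0$ large. So $X(t,\cdot)$ is a diffeomorphism from $(1,\ell+3)$ onto an interval containing $[0,\ell]$. The formula $U(t,X(t,\xi))=((1+r)^{-1},w-m,1+\vartheta)(t,\xi)$ defines the required solution, and $|U-U_M|\leq1/2$ for $K_0$ large. \qed

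\section{Flushing of large solutions}\label{Sec-Flush}

This section is devoted to Theorem \ref{Thm-Flush}. We consider solutions of \eqref{NSF}, \eqref{BC} with $M>0$, and we write
$$
v=1/\rho,\quad w=u-M,\quad\vartheta=\theta-1,\quad\sigma=w_x-(\rho\theta-1),\quad\dot f=f_t+uf_x.
$$
The functions $w$ and $\vartheta$ vanish at both ends, and
\begin{equation}\label{Mat}
\dot v=vw_x,\qquad\rho\dot w=\sigma_x,\qquad c_v\rho\dot\theta=\kappa\theta_{xx}+(\sigma-1)w_x.
\end{equation}
As $u\in L^1(0,T;W^{1,\infty})$, the particle paths are well defined. Each of them starts either at $t=0$ or at $x=0$.

\subsection{Basic estimates and global existence}

From \eqref{Mat} we get the relative entropy identity
\begin{equation}\label{Entropy}
\eta_t+(u\eta)_x+\mathcal D=Q_x,\qquad\mathcal D=\frac{w_x^2}\theta+\kappa\frac{\theta_x^2}{\theta^2},\qquad Q=\sigma w+\kappa\frac{\vartheta\theta_x}\theta.
\end{equation}
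Here $Q=0$ at both ends, $\eta=0$ at $x=0$ and $u\eta\geq0$ at $x=\ell$. Setting $E(t)=E(U(t))$ and $d(t)=\int_0^\ell\mathcal D\,dx$, we deduce
\begin{equation}\label{Decay}
E'+d\leq0.
\end{equation}
We shall often use the inequalities $(\sqrt\theta-1)^2\leq H(\theta)$ and $\rho(1+w^2+\theta)\leq C(1+\eta)$. By the Cauchy-Schwarz inequality, we also have on any interval $I$
\begin{equation}\label{Osc}
\Big(\int_I|w_x|+|(\sqrt\theta)_x|\Big)^2\leq C\int_I\theta\int_I\mathcal D.
\end{equation}
The momentum equation provides a potential $\varphi$ with $\varphi_x=\rho w$, $\varphi_t=\sigma-\rho uw$ and $\varphi(0,0)=0$. Then $\dot\varphi=\sigma$, and along each particle path
\begin{equation}\label{Rep}
\frac d{dt}\big(ve^{t-\varphi}\big)=\theta e^{t-\varphi}.
\end{equation}
This is the representation formula of \cite{KS}. The next two lemmas adapt the estimates of that paper to the boundary conditions \eqref{BC}.

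\begin{lemma}\label{Lem-Energy}
Assume that $1/B\leq\rho\leq B$ on a time interval. The following holds there, with constants depending on $B$ but not on $\ell\geq\ell_0$.
\begin{enumerate}
\item There is a functional $\mathcal A$, equivalent to $\int(w^2+w^4+\vartheta^2)$, such that
\begin{equation}\label{EstA}
\mathcal A'+c\norm{(w_x,\theta_x)}^2\leq C(1+\norm w_\infty^2)\mathcal A+CE.
\end{equation}
\item If $\zeta$ is Lipschitz, $0\leq\zeta\leq1$, $\dot\zeta=0$ and $|\zeta_x|\leq B/\ell_0$, then $\mathcal B=\int\zeta^2(w_x^2+\rho v_x^2)$ satisfies
\begin{equation}\label{EstB}
\mathcal B'+c\norm{\zeta w_{xx}}^2\leq C(1+\norm w_\infty^2+\norm\theta_\infty^2)\mathcal B+C\norm{(w_x,\theta_x)}^2.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Item 1.} The function $f=c_v\vartheta+w^2/2$ solves $\rho\dot f=(\kappa\theta_x+ww_x-\rho\theta w)_x$. We multiply this equation by $f$, and the momentum equation by $w^3$ and by $w$:
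\begin{align*}
\tfrac12\big(\textstyle\int\rho f^2\big)'+\tfrac12c_v\kappa\norm{\theta_x}^2&\leq C\norm{ww_x}^2+C\norm{\theta w}^2,\\
\tfrac14\big(\textstyle\int\rho w^4\big)'+2\norm{ww_x}^2&\leq C\norm{\theta w}^2,\\
\big(\textstyle\int\rho w^2\big)'+\norm{w_x}^2&\leq\norm{\rho\theta-1}^2\leq C(\norm\vartheta^2+E).
\end{align*}
Since $\norm{\theta w}^2\leq2\norm w^2+2\norm w_\infty^2\norm\vartheta^2$, we can take $\mathcal A=\int\rho(f^2+C'w^4+w^2)$ with $C'$ large.

\emph{Item 2.} We multiply $w_t=vw_{xx}-uw_x-\theta_x+\rho\theta v_x$ by $-(\zeta^2w_x)_x$, and use that $w_t=0$ at both ends and $\zeta_t=-u\zeta_x$. By Young's inequality, $(\norm{\zeta w_x}^2)'+c\norm{\zeta w_{xx}}^2$ is bounded by the right-hand side of \eqref{EstB}. Next, $(\partial_t+u\partial_x)v_x=vw_{xx}$, and $Mv_x=w_x$ at $x=0$. Therefore
$$
\Big(\int\rho\zeta^2v_x^2\Big)'\leq2\int\zeta^2v_xw_{xx}+\frac1M(\zeta w_x)^2(t,0).
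$$
We conclude with $(\zeta w_x)^2(t,0)\leq\ell_0^{-1}\norm{\zeta w_x}^2+2\norm{\zeta w_x}\norm{(\zeta w_x)_x}$ and Young's inequality.
\end{proof}

\begin{lemma}\label{Lem-Global}
For every $U_0\in H^1(0,\ell;\mathcal O)$ satisfying \eqref{BC}, the problem \eqref{NSF}, \eqref{BC} has a global solution starting from $U_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lem-Short}, it suffices to bound $\norm U_{H^1}$, $1/\rho$ and $1/\theta$ on bounded time intervals. In this proof the constants may depend on the time interval, on $\ell$ and on $U_0$.

By \eqref{Decay}, $\norm{\varphi_x}_{L^1}$ and $(\int\varphi)'=-\int(\rho\theta-1+\rho uw)$ are bounded, so $\varphi$ is bounded. Then \eqref{Rep} gives $v\geq c$ and $\norm{v(t)}_\infty\leq C+C\int_0^t\norm\theta_\infty$. By \eqref{Osc} and the bound on $\int\rho\theta$,
$$
\norm\theta_\infty+\norm w_\infty^2\leq C(1+d\norm v_\infty).
$$
As $d$ is integrable, Gronwall's lemma bounds $v$, and then $\int\norm w_\infty^2dt$. The inequality $c_v\rho\dot\theta-\kappa\theta_{xx}\geq-\rho^2\theta^2/4$ and the maximum principle give $\theta\geq c$. Now \eqref{EstA} bounds $(w,\vartheta)$ in $L^\infty(L^2)\cap L^2(H^1)$. Then \eqref{EstB} with $\zeta=1$ bounds $(w_x,v_x)$ in $L^\infty(L^2)$ and $w_{xx}$ in $L^2(L^2)$. It follows that $c_v\rho\theta_t-\kappa\theta_{xx}$ is bounded in $L^2(L^2)$, so $\theta$ is bounded in $L^\infty(H^1)$.
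\end{proof}

\subsection{Propagation of the incoming state}

The bounds just obtained deteriorate with $\ell$. The next proposition, which is the core of the proof, gives uniform ones.

\begin{proposition}\label{Prop-Front}
There exist $a>0$ and $M_0\geq2$, depending only on $c_v$ and $\kappa$, and for each $M\geq M_0$ there exists $\delta>0$, such that every global solution of \eqref{NSF}, \eqref{BC} with $\ell\geq\ell_0$ satisfies
$$
\frac12\leq\rho(t,\cdot)\leq2\quad\text{ and }\quad E(t)\leq e^{-2a(t-T_E)}\qquad\text{ for all }t>T_E:=\frac{E(0)}\delta+\ell.
$$
\end{proposition}

\begin{proof}
The parameters $a$, $M_0$ and $\delta\in(0,1]$ will be chosen in this order.

\smallskip\noindent{\it Choice of the origin of time.} By \eqref{Decay}, the function $t\mapsto\int_0^td-\delta t$ attains its maximum at some $t_0\leq E(0)/\delta$. We take $t_0$ as the new origin, so that
\begin{equation}\label{Sun}
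\int_0^td\leq\delta t\quad\text{ for all }t\geq0.
\end{equation}

\smallskip\noindent{\it The front.} We label the particles by $y(t,x)=Mt-\int_0^x\rho(t,x')\,dx'$. Then $\dot y=0$, and the particle entering at time $t$ has label $Mt$. Let $\tilde\eta(t,z)$ and $\tilde{\mathcal D}(t,z)$ be the values of $v\eta$ and $v\mathcal D$ at the particle with label $z$, both being $0$ if this particle is not in $[0,\ell]$ at time $t$. For $z\geq0$ we define
\begin{gather*}
\mathfrak e(t,z)=\tilde\eta(t,z)+\frac12\int_0^te^{s-t}\tilde{\mathcal D}(s,z)\,ds,\\
N(t,z)=\int_z^\infty e^{a(z'-z)}\mathfrak e(t,z')\,dz',\qquad J(t,z)=\int_z^\infty\big(e^{a(z'-z)}-1\big)\mathfrak e(t,z')\,dz'.
\end{gather*}
Both $N$ and $J$ vanish at $t=0$, and $\partial_zJ=-aN$. The function $N$ is continuous, and strictly decreasing in $z$ where it is positive. Hence
$$
Y(t)=\min\{z\geq t:\ N(s,z)\leq\delta\text{ for all }s\in[0,t]\}
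$$
is continuous and non-decreasing, with $Y(0)=0$. It is constant near any time at which $Y(t)>t$ and $N(t,Y(t))<\delta$. Therefore
\begin{equation}\label{Y1}
Y(t)\leq t+\frac1\delta\int_0^tN(s,Y(s))\,dY(s).
\end{equation}
Let $I(t)=\{x\in[0,\ell]:y(t,x)\geq Y(t)\}$. If not empty, this is an interval starting at $0$, and
\begin{equation}\label{Small}
\int_{I(t)}e^{a(y-Y(t))}\eta\,dx\leq\delta.
\end{equation}
We assume that, for some $t_*\geq0$,
\begin{equation}\label{Boot}
1/2\leq v(t,x)\leq2\quad\text{ for all }t\in[0,t_*],\ x\in I(t),
\end{equation}
and we shall prove that $|v-1|\leq1/4$ on this set. Since $I(0)=\{0\}$, $v$ is continuous and the set $\{(t,x):x\in I(t)\}$ is closed, this will show that \eqref{Boot} holds for every $t_*$.

\smallskip\noindent{\it Speed of the front.} In this step the constants depend only on $c_v$ and $\kappa$. By \eqref{Boot} and the inequality $\vartheta^2\leq2(1+\theta)H(\theta)$,
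$$
|Q|\leq C\big(\mathcal D+(1+\theta)\eta\big)\quad\text{ on }I(t).
$$
Let $x\in I(t)$. On $[(x-1)_+,x]$ we have $\int\theta\leq C$ by \eqref{Small} and \eqref{Boot}. This interval has length one or contains $0$, so it contains a point where $\theta\leq C$. Thus \eqref{Osc} gives $\theta\leq C(1+d(t))$ on $I(t)$.

For fixed $z$, we multiply \eqref{Entropy} by $g=(e^{a(y-z)}-1)_+$, which satisfies $\dot g=0$ and $g_x=-a\rho(g+1)\mathbf 1_{y>z}$. Evaluating the result at $z=Y(t)$ and using \eqref{Small}, we obtain
\begin{align*}
(\partial_tJ)(t,Y(t))&\leq-\frac12\int g\mathcal D+2a\int_{I(t)}(g+1)|Q|\\
&\leq\Big(Ca-\frac12\Big)\int g\mathcal D+Ca\,d(t)+Ca\delta(1+d(t)).
\end{align*}
We fix $a$ so that $Ca\leq1/2$. By the chain rule and \eqref{Sun},
$$
0\leq J(t,Y(t))=\int_0^t(\partial_tJ)(s,Y(s))\,ds-a\int_0^tN(s,Y(s))\,dY(s)\leq Ca\delta t-a\int_0^tN(s,Y(s))\,dY(s).
$$
With \eqref{Y1}, this yields
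\begin{equation}\label{Speed}
Y(t)\leq C_0t\quad\text{ on }[0,t_*],
\end{equation}
where $C_0$ depends only on $c_v$ and $\kappa$. We set $M_0=2C_0+2$ and fix $M\geq M_0$. Either $I(t)=[0,\ell]$, or the mass of $I(t)$ is $Mt-Y(t)\geq2t$. By \eqref{Boot}, it follows that
\begin{equation}\label{Length}
|I(t)|\geq\min(t,\ell).
\end{equation}

\smallskip\noindent{\it The density behind the front.} From now on the constants may also depend on $M$ and $\ell_0$, but not on $\delta$. Let $0<t_1\leq t_*$ and $x_1\in I(t_1)$, and let $x(t)$ be the particle path through $(t_1,x_1)$. Its label is at least $Y(t_1)\geq t_1$. Hence it starts from $x=0$ at a time $t_e>0$ with $t_1\leq Mt_e$. As $Y$ is non-decreasing, $x(t)\in I(t)$ on $[t_e,t_1]$. We attach to this path the cell
$$
\mathcal C(t)=[k(t)-b,k(t)],\qquad b=\ell_0\min(1,t_e),\qquad k(t)=\max(x(t),b).
$$
It contains $x(t)$, and lies in $I(t)$ by \eqref{Length}. Let $d_{\mathcal C}(t)=\int_{\mathcal C(t)}\mathcal D$, and let $\Delta=[t_-,t_+]\subset[t_e,t_1]$ have length at most $1$. We claim that
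\begin{equation}\label{Cell}
|\Delta|\leq Cb,\qquad\int_\Delta d_{\mathcal C}\leq C\delta b.
\end{equation}
If $t_e<1$, this follows from $t_1\leq Mt_e$ and \eqref{Sun}. If $t_e\geq1$, then $b=\ell_0$. For $t\in\Delta$, the labels in $\mathcal C(t)$ are at least $\min(Mt_e,Mt-2)$, and $Mt-2\geq C_0(t+1)$. By \eqref{Speed} they are all at least $Y(t_+)$. Hence $\int_\Delta d_{\mathcal C}\leq2eN(t_+,Y(t_+))\leq2e\delta$, which proves \eqref{Cell}.

By \eqref{Osc}, \eqref{Small} and \eqref{Boot},
$$
\int_{\mathcal C}\big(|w|+|\rho\theta-1|\big)\leq C\sqrt\delta,\qquad\int_{\mathcal C}|w_x|\leq C\sqrt{d_{\mathcal C}},\qquad\sup_{\mathcal C}(\sqrt\theta-1)^2\leq C\Big(\frac\delta b+d_{\mathcal C}\Big).
$$
The last bound and \eqref{Cell} give
\begin{equation}\label{ThetaPath}
\int_\Delta|\theta(t,x(t))-1|\,dt\leq C\sqrt\delta.
\end{equation}
Let $\Phi(t)$ be the mean value of $\varphi$ on $\mathcal C(t)$. Then $|\varphi(t,x(t))-\Phi(t)|\leq\int_{\mathcal C}\rho|w|\leq C\sqrt\delta$. For almost every $t$, either $k'=u(t,x(t))$, or $k'=0$ and $\mathcal C(t)=[0,b]$. In both cases $|k'-u|\leq M+C\sqrt{d_{\mathcal C}}$ on $\mathcal C(t)$, so that
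$$
|\Phi'|=\frac1b\Big|\int_{\mathcal C}\big(\sigma+(k'-u)\rho w\big)\Big|\leq\frac Cb\big(\sqrt\delta+\sqrt{d_{\mathcal C}}\big).
$$
By \eqref{Cell}, the oscillation of $\varphi(t,x(t))$ on $\Delta$ is thus at most $C\sqrt\delta$. Inserting this bound and \eqref{ThetaPath} in \eqref{Rep}, we get
$$
|v(t,x(t))-1|\leq e^{-(t-t_-)}|v(t_-,x(t_-))-1|+C\sqrt\delta,\qquad t\in\Delta.
$$
We iterate over intervals of length one, starting from $v(t_e,0)=1$, and obtain $|v(t_1,x_1)-1|\leq C\sqrt\delta$. We fix $\delta$ so that this is at most $1/4$.

\smallskip\noindent{\it Conclusion.} The bounds \eqref{Boot}, \eqref{Speed} and \eqref{Length} now hold for all times. For $t>\ell$ we have $I(t)=[0,\ell]$, and there $y-Y(t)\geq Mt-2\ell-C_0t\geq2(t-\ell)$. By \eqref{Small}, $E(t)\leq e^{-2a(t-\ell)}$. It remains to restore the original origin of time.
\end{proof}

\subsection{Proof of Theorem \ref{Thm-Flush}}

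We take the solution given by Lemma \ref{Lem-Global}. Let $K'$ be large, $T'=T_E+K'\ell$ and $\beta=e^{-2aK'\ell}$. The constants below are independent of $K'$. For $t\geq T'$, Proposition \ref{Prop-Front} gives $1/2\leq\rho\leq2$, $E\leq\beta$ and $\int\theta\leq C\ell$. By \eqref{Decay} and \eqref{Osc},
$$
\int_{T'}^\infty d\leq\beta,\qquad\int_{T'}^\infty\norm w_\infty^2\leq C\ell\beta.
$$
Choose $t_1\in[T',T'+\ell]$ with $d(t_1)\leq\beta/\ell$. Then $\norm{\log\theta(t_1)}_\infty^2+\norm{w(t_1)}_\infty^2\leq C\beta$, so $\mathcal A(t_1)\leq C\ell\beta$. By \eqref{EstA},
\begin{equation}\label{SmallA}
\sup_{[t_1,t_1+3\ell]}\mathcal A+\int_{t_1}^{t_1+3\ell}\norm{(w_x,\theta_x)}^2\leq e^{C\ell}\beta.
\end{equation}
In particular $\int_{t_1}^{t_1+3\ell}\norm\theta_\infty^2\leq C\ell$ if $K'$ is large. We apply \eqref{EstB} with
$$
\zeta(t,x)=\min\Big\{1,\ \frac1\ell\Big(M(t-t_1)-\int_0^x\rho\Big)_+\Big\},
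$$
which vanishes at $t=t_1$ and equals $1$ for $t\geq t_1+2\ell$. This gives $\mathcal B\leq e^{C\ell}\beta$ on $[t_1,t_1+3\ell]$. By \eqref{SmallA}, there is $t_2\in[t_1+2\ell,t_1+3\ell]$ with $\norm{\theta_x(t_2)}^2\leq e^{C\ell}\beta$. Together with the bounds on $E$, $\mathcal A$ and $\mathcal B$, this shows that
$$
\norm{U(t_2)-U_M}_{H^1}^2\leq e^{(C-2aK')\ell},\qquad t_2\leq\frac{E(0)}\delta+(K'+5)\ell.
$$
We conclude by taking $K'$ large in terms of $K$. \qed

\section{Following a viscous shock}\label{Sec-Shock}

We now prove Theorem \ref{Thm-Shock}. We use Gilbarg's theorem \cite{Gilbarg}: for an ideal polytropic gas with positive viscosity and conductivity, every compressive shock of speed $\varsigma$ has a smooth $\mathcal O$-valued traveling wave profile $\mathcal U(x-\varsigma t)$. The end states are hyperbolic rest points (a node and a saddle) of the profile equations. Hence, for some $a>0$, the derivatives of $\mathcal U$ and its distance to the corresponding end state are $O(e^{-a|x|})$.

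We need a solution which starts exactly from $U_a$ on $(0,\ell)$ and remains close to this wave. We obtain it by damping the perturbation near the shock layer whenever the layer is outside $[0,\ell]$.

\smallskip\noindent{\it The damped system.} System \eqref{NSF} reads $U_t+\mathbf A(U)U_x=\mathbf B(U)U_{xx}+\mathbf G(U,U_x)$, with
$$
\mathbf A=\begin{pmatrix}u&\rho&0\\\theta/\rho&u&1\\0&\theta/c_v&u\end{pmatrix},\qquad\mathbf B=\operatorname{diag}\Big(0,\frac1\rho,\frac\kappa{c_v\rho}\Big),\qquad\mathbf G=\Big(0,0,\frac{u_x^2}{c_v\rho}\Big).
$$
The matrix $\mathbf S=\operatorname{diag}(\theta/\rho,\rho,c_v\rho/\theta)$ makes $\mathbf{SA}$ symmetric. Let $\Lambda,R,n\geq1$ be parameters. For $t\in[0,2n\ell]$ we set
$$
x_c(t)=\varsigma(t-n\ell),\qquad V(t,x)=\mathcal U(x-x_c(t)),\qquad g(t,x)=e^{-a|x-x_c(t)|}.
$$
Let $\psi\in C_c^\infty((-2,2);[0,1])$ be equal to $1$ on $[-1,1]$, and let
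$$
b(t,x)=\Lambda\,\psi\Big(\frac{x-x_c(t)}R\Big)\ \text{ if }|x_c(t)|\geq\ell+2R,\qquad b(t,x)=0\ \text{ otherwise}.
$$
Note that $b=0$ for $x\in[0,\ell]$. With a cut-off function $\zeta\in C_c^\infty(-1,\ell+1)$ equal to $1$ on $[0,\ell]$, whose derivatives are bounded independently of $\ell$, we solve on the whole line
\begin{equation}\label{Damped}
\left\{\begin{array}{l}
U_t+\mathbf A(U)U_x=\mathbf B(U)U_{xx}+\mathbf G(U,U_x)-b(U-V),\\
U(0)=V(0)+\zeta(U_a-V(0)).
\end{array}\right.
\end{equation}
This system is symmetric hyperbolic-parabolic. By the classical local theory \cite{VH,Kawashima}, it has a solution with $W=U-V\in C^0(H^2(\R))$, whose last two components $W^p$ belong to $L^2(H^3(\R))$. This solution can be continued as long as $\norm W_{H^2}$ stays below a small constant, which keeps $U$ in a fixed compact subset of $\mathcal O$.

\smallskip\noindent{\it Energy estimate.} We have $W_t+\mathbf A(U)W_x-\mathbf B(U)W_{xx}+bW=\mathcal R$, where
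$$
\mathcal R=-(\mathbf A(U)-\mathbf A(V))V_x+(\mathbf B(U)-\mathbf B(V))V_{xx}+\mathbf G(U,U_x)-\mathbf G(V,V_x).
$$
Let $|W|_2^2=\sum_{j\leq2}|\partial_x^jW|^2$ and $\mathcal E=\sum_{j\leq2}\int\mathbf S(U)\partial_x^jW\cdot\partial_x^jW$. We differentiate the equation $j\leq2$ times and multiply by $\mathbf S(U)\partial_x^jW$. For $j=2$, we integrate by parts once in the diffusion terms and in the last two components of $\mathcal R$. The diffusion produces $-c\sum_{j\leq2}\|\partial_x^{j+1}W^p\|^2$. The first component of $\mathcal R$ contains no derivative of $W$, and every derivative of $V$ is $O(g)$. Hence the commutators and the terms coming from $\mathcal R$ are bounded by
$$
C\int\big(g+\norm W_{H^2}\big)\big(|W|_2+|W^p_{xxx}|\big)|W|_2.
$$
The coefficients satisfy $|\mathbf S_t|+|(\mathbf{SA})_x|\leq C(g+\Lambda\norm W_{H^2}+\norm{W^p_{xxx}})$, and $|b_x|+|b_{xx}|\leq C\Lambda/R$. Absorbing $W^p_{xxx}$ by Young's inequality, we obtain
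\begin{equation}\label{ShockE}
\mathcal E'\leq\int\Big[C\Big(g+\frac\Lambda R+\Lambda\norm W_{H^2}\Big)-cb\Big]|W|_2^2,
\end{equation}
with $c,C$ independent of $\Lambda$, $R$, $n$ and $\ell$.

\smallskip\noindent{\it Choice of the parameters.} We fix $\Lambda\geq C/c$. Then $Cg-cb\leq Ce^{-aR}$ on $\R$ whenever the damping is active. We next fix $R$ large and $\omega_0>0$ small so that, as long as $\norm W_{H^2}\leq\omega_0$, \eqref{ShockE} gives $\mathcal E'\leq\frac14a|\varsigma|\mathcal E$ at such times. The damping is inactive during a time at most $2(\ell+2R)/|\varsigma|\leq C\ell$, and then $\mathcal E'\leq C\mathcal E$.

At $t=0$, the support of $\zeta$ lies on the side of $U_a$ for $n$ large, at distance at least $|\varsigma|n\ell-\ell-1$ from $x_c(0)$. Hence $\mathcal E(0)\leq e^{(C-2a|\varsigma|n)\ell}$, and
$$
\mathcal E(t)\leq e^{(C-\frac32a|\varsigma|n)\ell},\qquad t\leq2n\ell,
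$$
with $C$ independent of $n$. For $n$ large this keeps $\norm W_{H^2}$ below $\omega_0$, so the solution of \eqref{Damped} exists on $[0,2n\ell]$. Its restriction to $(0,\ell)$ solves \eqref{NSF} and starts from $U_a$. Since $\norm{V(2n\ell)-U_b}_{H^1(0,\ell)}\leq e^{(C-a|\varsigma|n)\ell}$, Theorem \ref{Thm-Shock} follows by taking $n$ large in terms of $K$. \qed

\section{Proof of Theorem \ref{Thm-Main}}\label{Sec-Proof}

We return to the original variables. By reflection we may assume $\overline u>0$.

\subsection{A chain of shocks ending at the target}

\begin{lemma}\label{Lem-Chain}
Let $\overline U\in\mathcal O$ with $\overline u\geq0$. There is $U_*=(\rho_*,u_*,\theta_*)\in\mathcal O$ with $u_*/\sqrt{\theta_*}\geq M_0$ such that either $U_*\to\overline U$, or $U_*\to U'\to\overline U$ for some state $U'$ with positive velocity.
\end{lemma}

\begin{proof}
Let $\nu=1/(2c_v+1)$. We parametrize the compressive shocks having $\overline U$ behind them by the ratio $\alpha\in(0,1)$ of the pressure ahead to the pressure behind. By the Rankine-Hugoniot relations \cite{CF}, the state ahead $U'=(\rho',u',\theta')$ and the speed $\varsigma$ are given by
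\begin{gather*}
\rho'=\overline\rho\,\frac{\alpha+\nu}{1+\nu\alpha},\qquad\theta'=\overline\theta\,\frac{\alpha(1+\nu\alpha)}{\alpha+\nu},\qquad u'=\overline u\mp j(\alpha),\qquad\varsigma=\overline u\pm q(\alpha),\\
j(\alpha)=(1-\alpha)\sqrt{\frac{(1-\nu)\overline\theta}{\alpha+\nu}},\qquad q(\alpha)=\sqrt{\frac{(\alpha+\nu)\overline\theta}{1-\nu}}.
\end{gather*}
The state $U'$ lies on the right for the upper signs, and on the left for the lower ones.

If $\overline u\leq q(0)$, we take the lower signs. Then $\varsigma<0$, so $U'\to\overline U$, and $u'/\sqrt{\theta'}\to+\infty$ as $\alpha\to0$. This settles the case $\overline u/\overline\theta^{1/2}\leq(\nu/(1-\nu))^{1/2}$.

Otherwise we take the upper signs. Then $\varsigma>0$, and again $U'\to\overline U$. If $\overline u>j(0)$, then $u'/\sqrt{\theta'}\to+\infty$ as $\alpha\to0$. If $\overline u\leq j(0)$, the increasing function $u'$ vanishes at some $\alpha_0\in[0,1)$, and $u'/\sqrt{\theta'}\to0^+$ as $\alpha\to\alpha_0^+$. (When $\alpha_0=0$, this is because $u'=O(\alpha)$ and $\theta'\geq c\alpha$.) For $\alpha$ close to $\alpha_0$, the first case therefore applies to $U'$.
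\end{proof}

\subsection{Conclusion}

We fix the states given by Lemma \ref{Lem-Chain}, and set $M=u_*/\sqrt{\theta_*}$ and
$$
U_*^n=(2^n\rho_*,\,2^nu_*,\,4^n\theta_*),\qquad n\geq0.
$$
We choose $\ell_0\in(0,1]$ smaller than $\rho\sqrt\theta L$ for each state of the chain. Then $\ell\geq\ell_0$ for all $\varepsilon\in(0,1]$ and all the reference states used below. With reference state $U_*^n$, the scaling \eqref{Scaling} turns $U_*^n$ into $U_M$, with the same $M$ for all $n$.

Suppose that, in these variables, a state has relative entropy at most $E_*\ell$. We apply successively Lemma \ref{Lem-Short}, Theorem \ref{Thm-Flush} with $K=K_0$, and Theorem \ref{Thm-Local}. They drive this state exactly to $U_*^n$, in a time which in the original variables is at most
\begin{equation}\label{Time}
C(1+E_*)\,\frac L{2^n\sqrt{\theta_*}},
\end{equation}
with $C$ independent of $n$ and $\varepsilon$. In the scaled variables, the controls are bounded in terms of $M$ and of the supremum of $|\log\rho|+|u|+|\log\theta|$ for the starting state, and $\int_0^\ell\rho(1+u^2+\theta)\leq C(1+E_*)\ell$ throughout.

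\smallskip\noindent{\it From $U_0$ to $U_*^n$.} With reference state $U_*^n$, the scaled initial density is of order $2^{-n}$, the scaled velocity is bounded and $H(\theta)=O(n)$, uniformly for data satisfying \eqref{Data}. Since $\rho H(1/\rho)=1-\rho+\rho\log\rho$, the function $\eta$ tends uniformly to $1$ as $n\to\infty$. We fix $n$, depending on $A$ but not on $\varepsilon$, such that $\eta\leq2$. We then reach $U_*^n$ within the time \eqref{Time} with $E_*=2$.

\smallskip\noindent{\it From $U_*^n$ to $U_*$.} With reference state $U_*^k$, the state $U_*^{k+1}$ becomes $(2,2M,4)$. Its relative entropy is $E_*\ell$, with $E_*$ independent of $k$. We go from $U_*^{k+1}$ to $U_*^k$ for $k=n-1,\dots,0$. By \eqref{Time}, the total time spent so far is at most $CL\theta_*^{-1/2}\sum_{k\geq0}2^{-k}$, whatever $A$ and $\varepsilon$.

\smallskip\noindent{\it From $U_*$ to $\overline U$.} For each shock $U_a\to U_b$ of the chain, we take $U_b$ as reference state. Its velocity is positive, so Theorem \ref{Thm-Local} applies and provides a constant $K_0$. Theorem \ref{Thm-Shock} with $K=K_0$, followed by Theorem \ref{Thm-Local}, drives $U_a$ exactly to $U_b$. The time is bounded independently of $\varepsilon$, and the solution stays in a compact subset of $\mathcal O$ independent of $\varepsilon$.

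\smallskip
The concatenation of these finitely many solutions is a solution. It reaches $\overline U$ before a time $T_*$ which depends only on $L$, $c_v$, $\kappa$ and $\overline U$, and we extend it by $\overline U$ up to time $T$. As $n$ does not depend on $\varepsilon$, the bounds obtained at each stage give \eqref{Cost} and the bound on $\int_0^L\rho(1+u^2+\theta)$. \qed

\section{Further comments}\label{Sec-Further}

\noindent{\bf Targets at rest.} Lemma \ref{Lem-Chain} allows $\overline u=0$, and the assumption $\overline u\neq0$ is only used in the last application of Theorem \ref{Thm-Local}. If $\overline u=0$, the proof therefore shows that for every $K>0$ one can achieve $\|U(T)-\overline U\|_{L^\infty}\leq e^{-K/\varepsilon}$, in a time independent of $\varepsilon$ and $U_0$ and with the bounds \eqref{Cost}. We do not know whether a state at rest can be reached exactly with uniformly bounded controls.

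\smallskip\noindent{\bf The control time and the inviscid limit.} We have not tried to optimize $T_*$. Also, \eqref{Cost} is a bound on the controls: inside the interval, during the stages given by Theorem \ref{Thm-Flush}, our uniform bounds are those of the relative entropy. We make no claim about the convergence of the controlled trajectories to a solution of the Euler equations as $\varepsilon\to0$.

\smallskip\noindent{\bf Higher dimensions.} The argument of Section \ref{Sec-Shock} needs no stability of the shock, which makes it a natural tool for planar shocks as well. On the other hand, Proposition \ref{Prop-Front} relies on \eqref{Osc} and on the potential $\varphi$, both of which are specific to dimension one.

\appendix
\section{Proof of Lemma \ref{Lem-Short}}\label{App}

On a short interval $[0,\tau]$, we prescribe boundary values for $(u,\theta)$ which are affine in time and go from those of $U_0$ to $(M,1)$. For the density we consider two cases.
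\begin{itemize}
\item[(a)] No boundary value is prescribed. We solve the continuity equation on $\R$, after extending $\rho_0$ by constants and the velocity by a fixed linear extension operator.
\item[(b)] The data satisfy $(u_0,\theta_0)=(M,1)$ at both ends, and we prescribe $\rho(t,0)$, affine from $\rho_0(0)$ to $1$.
\end{itemize}
Item 1 is case (b) with $\rho_0(0)=1$. Item 2 is obtained by applying (a) and then (b), each for a short enough time. In this appendix the constants may depend on $\ell$, $M$, $\norm{U_0}_{H^1}$ and the lower bounds for $\rho_0,\theta_0$, but not on $\tau$.

We set
$$
\langle f\rangle=\tau^{1/4}\big(\norm{f_t}_{L^2(L^2)}+\norm{f_{xx}}_{L^2(L^2)}+\norm{f_x}_{L^\infty(L^2)}\big).
$$
If $f(0)$ is bounded in $H^1$ and $\langle f\rangle\leq B$, interpolation gives
\begin{equation}\label{Interp}
\norm{f-f(0)}_{L^\infty(L^2)}\leq B\tau^{1/4},\qquad\norm f_{L^\infty(L^\infty)}+\norm{f_x}_{L^2(L^\infty)}\leq C_B.
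\end{equation}
The boundary data have liftings with $\langle\cdot\rangle\leq C$. Indeed, one can combine an affine function of $x$ with $(t/\tau)\psi(x/\sqrt\tau)$ and $(t/\tau)\psi((\ell-x)/\sqrt\tau)$, where $\psi$ is as in Section \ref{Sec-Shock}.

Let $\mathcal K$ be the set of pairs $(\hat u,\hat\theta)$ having the prescribed initial and boundary values, with $\langle\hat u\rangle\leq B$ and $\langle\hat\theta\rangle\leq B'$. It is convex, compact in $L^2(H^1)$, and non-empty for $B,B'$ large. Given $(\hat u,\hat\theta)\in\mathcal K$, let $\rho$ solve $\rho_t+(\rho\hat u)_x=0$ as in (a) or (b). By \eqref{Interp}, $\log\rho$ varies by at most $C_B\sqrt\tau\leq1$ along the characteristics, for $\tau$ small. In case (b), $M\rho_x=-\rho_t-\rho\hat u_x$ at $x=0$, so $\int_0^\tau\rho_x(t,0)^2dt\leq C_B/\tau$. In both cases the energy estimate for $\rho_x$ gives $\norm{\rho_x}_{L^\infty(L^2)}\leq C_B\tau^{-1/2}$.

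We then solve, with the prescribed initial and boundary values,
$$
\rho u_t-u_{xx}=-\rho\hat u\hat u_x-(\rho\hat\theta)_x,\qquad c_v\rho\theta_t-\kappa\theta_{xx}=-c_v\rho\hat u\hat\theta_x-\rho\hat\theta\hat u_x+\hat u_x^2.
$$
We have $\norm{\hat u_x^2}_{L^2(L^2)}\leq C_B\tau^{-1/4}$, and all the other source terms are bounded in $L^2(L^2)$ by $C_{B,B'}$. Subtracting the liftings and multiplying by the time derivatives, we find
$$
\langle u\rangle\leq C+C_{B,B'}\tau^{1/4},\qquad\langle\theta\rangle\leq C_B+C_{B,B'}\tau^{1/4}.
$$
Choosing $B$, then $B'$, then $\tau$, we see that $(\hat u,\hat\theta)\mapsto(u,\theta)$ maps $\mathcal K$ into itself. This map is continuous in $L^2(H^1)$, by the above bounds, compactness and uniqueness for the linear problems. Schauder's theorem provides a fixed point.

For this fixed point, $c_v\rho\dot\theta-\kappa\theta_{xx}+\rho u_x\theta\geq0$ and $\int_0^\tau\norm{u_x}_\infty\leq C\sqrt\tau$. The maximum principle thus bounds $\theta$ from below by a positive constant independent of $\tau$, and $U$ is a solution with values in a compact subset of $\mathcal O$ independent of $\tau$. Finally, \eqref{Interp} and the formula for $\rho$ along the characteristics show that $\sup_{[0,\tau]}\norm{U(t)-U_0}\to0$ as $\tau\to0$. Hence $\sup_{[0,\tau]}|E(U(t))-E(U_0)|\to0$, which completes the proof. \qed

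\end{document}
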